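\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\step}[2]{\smallskip\noindent\textbf{#1)} \emph{#2}}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Markov operators that are analytic on $L^1$]{Pointwise convergence for Markov operators that are analytic on $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Ritt operator, analytic semigroup, maximal inequality, pointwise ergodic theorem, Orlicz class, reversible Markov chain.}
\subjclass[2020]{47A35, 47D07, 42B25, 60J27}

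\begin{abstract}
We study almost everywhere convergence for symmetric Markov semigroups that are bounded analytic on $L^1$, and for the powers of selfadjoint Markov operators that satisfy Ritt's condition on $L^1$. For $1<p<\infty$, analyticity on $L^p$ is known to imply the maximal inequality on $L^p$.

We prove that this principle has no endpoint at $p=1$. There are a positive definite Markov operator $T$, Ritt on both $L^1$ and $L^\infty$, and an integrable $f\ge0$ such that $\limsup_k T^kf=+\infty$ almost everywhere. The operator embeds in a semigroup that is bounded on $L^1$ in every sector of half-angle less than $\pi/2$.

We also determine the exact integrability that is needed. Under analyticity on $L^1$, a weak type maximal inequality and pointwise convergence hold in $L\log\log\log L$, and convergence fails in every larger Orlicz class.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
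\tableofcontents

\section{Introduction}

This paper deals with the pointwise behaviour of linear diffusions with integrable data. On a probability space $(\Omega,\mu)$ we consider the solution $P_tf=e^{-tA}f$ of
\[
\partial_tu+Au=0,\qquad u(\cdot,0)=f,
\]
where $(P_t)$ is a symmetric Markov semigroup. We also consider its discrete counterpart $T^kf$, where $T$ is a selfadjoint Markov operator. Our standing hypothesis is \emph{analyticity on $L^1$}: for some $C_0\ge1$,
\begin{align}
\|AP_t\|_{1\to1}&\le C_0/t &&\text{for all } t>0,\tag{A}\label{A}\\
\|T^k(I-T)\|_{1\to1}&\le C_0/(k+1) &&\text{for all } k\ge0.\tag{R}\label{R}
\end{align}
An operator satisfying \eqref{R} is called a \emph{Ritt operator} on $L^1$. See \cite{Lyu99,NaZe99} for the equivalent resolvent condition.

The theory for $1<p<\infty$ is well understood. By Stein \cite{Ste61,Ste70} and Rota \cite{Rot62}, the maximal function $Mf:=\sup_{t>0}|P_tf|$ is bounded on $L^p$, and $P_tf$ converges almost everywhere, even for $f\in L\log L$. Le Merdy and Xu \cite{LMXu12a} showed that analyticity can replace symmetry: the maximal inequality holds for every positive contractive semigroup, and every positive contraction, that satisfies the $L^p$ version of \eqref{A} or \eqref{R}.

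For $p=1$, Ornstein \cite{Orn68} proved that symmetry alone does not give convergence. But symmetry gives analyticity on $L^p$ only for $1<p<\infty$, so his theorem leaves the endpoint of the Le Merdy--Xu theorem undecided:
\begin{center}
\emph{Does analyticity on $L^1$ imply almost everywhere convergence for every $f\in L^1$?}
\end{center}
There are reasons to expect that it does. The answer is yes for the usual examples, such as heat semigroups with Gaussian bounds on doubling spaces and the semigroups generated by fractional powers. Moreover, \eqref{A} gives at once
\begin{equation}\label{eq:block}
\Big\|\sup_{s\le t\le2s}|P_tf|\Big\|_1\le(1+C_0)\|f\|_1\qquad\text{for all } s>0,
\end{equation}
so nothing can go wrong inside a single dyadic block of times. To our knowledge the question has remained open. We answer it in the negative, and we find the exact substitute for $L^1$.

\subsection*{Outline of results}
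The definitions and the classical estimates are collected in Section \ref{sec:def}. The central object of the paper is a family of finite reversible chains, built in Section \ref{sec:chain}. They satisfy \eqref{A} with a common constant, while their weak type $(1,1)$ constants tend to infinity. Mass is sent through long \emph{delay lines} into a binary tree, with arrival times arranged so that the same mass is counted at every level of the tree. An accurate delay line would violate \eqref{A}. We therefore let it leak so strongly that almost no mass gets through, and we reuse the leaked mass at a much longer time scale. No single scale contributes much, in agreement with \eqref{eq:block}, but the number of scales is huge.

In Section \ref{sec:div} we take a product of such chains. The result is a selfadjoint Ritt operator on $L^1$ and a function $f\in L^1$ with
\[
\limsup_{k\to\infty}T^kf=+\infty\qquad\text{almost everywhere}
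\]
(Theorem \ref{thm:div}). The Littlewood--Paley square function and all the variation norms of $(T^kf)$ are infinite as well.

Section \ref{sec:max} shows that the construction cannot be improved. Put
\begin{equation}\label{eq:Phi}
\ell(s):=\log\log\log\big(s+e^{e^e}\big),\qquad \Phi(s):=s\,\ell(s).
\end{equation}
We prove in Theorem \ref{thm:max} that \eqref{A} implies
\[
\mu\{Mf>\lambda\}\le C\int_\Omega\Phi\big(|f|/\lambda\big)\dd\mu,
\]
and likewise in discrete time. The two theorems together characterize the Orlicz classes in which pointwise convergence holds (Corollary \ref{cor:iff}). Section \ref{sec:open} contains some comments, and the Appendix carries out the passage from semigroups to powers.

\medskip
\noindent{\bf Some related works.} Variational inequalities and further convergence results for $p>1$ are found in \cite{LMXu12b,CoCuLi14}. At $p=1$, the positive results that we know for Ritt operators concern convolution powers under additional assumptions on the measure \cite{BeCa99,Cun16}, or square functions smaller than the classical one \cite{HuRe23}. The closest negative results are Ornstein's example and Tao's version of it for the free group \cite{Tao15}. The use of time delays goes back to those two papers, but no analyticity on $L^1$ is asserted in them. Our arrangement of arrival times is modelled on the Cantor sets of zero capacity in parabolic potential theory, cf.\ \cite{TaWa85}.

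Two recent papers on the Euclidean heat semigroup are close to Section \ref{sec:max}. Spector and Stockdale \cite{SpSt26} bound its weak type constant by the logarithm of the dimension. They separate low frequencies in time, which cost a logarithm, from high frequencies, which are exponentially small. We follow the same division, with different estimates for both parts. Wang, Yu, Zhang, Zhang and Zhao \cite{WYZZZ26} prove an $L\log\log\log L$ bound for that semigroup uniformly in the dimension, without a matching lower bound. Their theorem and ours do not contain each other: theirs is specific to the Gaussian kernel, whose constant $C_0$ grows with the dimension.

\medskip
\noindent{\bf Notation and conventions.} All spaces are complex, $\|\cdot\|_{p\to p}$ is the operator norm on $L^p$, and $p'=p/(p-1)$. For $0<\varphi<\pi$ we put $\Sigma_\varphi:=\{z\ne0:|\arg z|\le\varphi\}$. We will often use that
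\begin{equation}\label{eq:kappa}
|z|+q\le\kappa|z+q|\qquad\text{for } z\in\Sigma_\varphi,\ q\ge0,\qquad\text{where } \kappa:=1/\cos(\varphi/2).
\end{equation}

\section{Definitions and classical estimates}\label{sec:def}

\begin{definition}[Symmetric Markov operators]
A bounded operator $T$ on $L^1(\mu)$ is \textup{symmetric Markov} if it preserves positivity, $T1=1$, and it is selfadjoint on $L^2(\mu)$. A \textup{symmetric Markov semigroup} is a strongly continuous semigroup of such operators.
\end{definition}

\begin{remark}\label{rem:sector}\rm
Under \eqref{A} we have $\|A^qP_t\|_{1\to1}\le(C_0q/t)^q\le q!\,(eC_0/t)^q$. Let $\sin\theta_0=1/(2eC_0)$. The Taylor series then extends $P_t$ analytically to a neighbourhood of $\Sigma_{\theta_0}$, with $\|P_z\|_{1\to1}\le2$ in $\Sigma_{\theta_0}$. Interpolating with $L^2$,
\begin{equation}\label{eq:sector}
\|P_z\|_{p\to p}\le2\qquad\text{for } z\in\Sigma_{\theta_0},\ 1\le p\le2.
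\end{equation}
The same series provides a version of $P_tf(x)$ that is real analytic in $t>0$ for a.e.\ $x$, and we always use this version. Conversely, a bound for $\|P_z\|_{1\to1}$ in some sector implies \eqref{A} by Cauchy's formula.
\end{remark}

The following facts do not require \eqref{A}.

\begin{theorem}[Classical estimates]\label{thm:classical}
Let $(P_t)$ be a symmetric Markov semigroup and $1<p\le2$. Then:
\begin{enumerate}[\rm(a)]
\item \textup{(Maximal function)} $\|Mf\|_p\le p'\|f\|_p$.
\item \textup{(Dual form)} If $E_1,\dots,E_N$ are disjoint sets, $s_i\ge0$ and $2\le q<\infty$, then
\[
\Big\|\sum_iP_{s_i}\one_{E_i}\Big\|_q\le q\,\mu\Big(\bigcup_iE_i\Big)^{1/q}.
\]
\item \textup{(Square function)} $\big\|\big(\sum_{k\in\Z}|P_{2^{k-1}}f-P_{2^k}f|^2\big)^{1/2}\big\|_p\le p'\|f\|_p$.
\item \textup{(Convergence)} If $f\in L^p$, then $P_tf$ converges a.e.\ as $t\to0^+$ and as $t\to\infty$.
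\end{enumerate}
\end{theorem}

Indeed, by Rota's theorem \cite{Rot62}, any finite sequence $(P_{s_i}f)$ with increasing times is the image, under one fixed conditional expectation, of a reverse martingale generated by $f$. Hence (a) and (c) follow from Doob's inequality and from Burkholder's square function inequality \cite{Bur88}. Part (b) is dual to (a), and (d) is in \cite[Chapter III]{Ste70}.

We will also use the standard resolvent criterion, cf.\ \cite[Section 2.5]{Paz83}. Let $0<\omega<\pi/2$ and $\omega+\pi/2<\varphi<\pi$, and let $A$ be a bounded operator on a Banach space. Then
\begin{equation}\label{eq:criterion}
\sup_{z\in\Sigma_\varphi}\|z(z+A)^{-1}\|\le C\qquad\Longrightarrow\qquad\sup_{z\in\Sigma_\omega}\|e^{-zA}\|\le C',
\end{equation}
where $C'$ depends only on $C$, $\varphi$ and $\omega$.

\section{Finite chains with a large maximal function}\label{sec:chain}

\begin{theorem}[Properties of the finite chains]\label{thm:chain}
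For every integer $d\ge1$ there are a finite probability space $(S,\mu)$, a symmetric Markov semigroup $e^{-tA}$ on it, and a function $f\ge0$ with $\int f\dd\mu=1$, such that:
\begin{enumerate}[\rm(a)]
\item \textup{(Analyticity)} For every $\omega<\pi/2$ there is $C_\omega$, independent of $d$, such that $\|e^{-zA}\|_{1\to1}\le C_\omega$ for all $z\in\Sigma_\omega$.
\item \textup{(Relaxation)} Let $\Pi g:=\int g\dd\mu$. There are $C_d,\eta>0$, depending on $d$, such that $\|e^{-zA}-\Pi\|_{1\to1}\le C_de^{-\eta\Real z}$ for $\Real z\ge0$.
\item \textup{(Height)} $\|f\|_\infty\le\exp\exp\exp(23d)$.
\item \textup{(Large maximal function)} There is $G\subset S$ with $\mu(G)\ge1/3$ such that, for each $x\in G$, some time $t(x)\ge1$ with $4^dt(x)\in\Z$ satisfies
\[
e^{-t(x)A}f(x)\ge d/300 .
\]
\end{enumerate}
\end{theorem}

The proof takes up this section. We first build a directed chain, which is not reversible, and then we symmetrize it. It is convenient to let generators act on measures, with the total variation norm $\|\cdot\|$. Given jump rates $k(x,y)\ge0$, we put
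\[
A\delta_x:=\sum_yk(x,y)(\delta_x-\delta_y),
\]
so that $e^{-tA}\nu$ is the law at time $t$ of the chain started from $\nu$. If $\mu(x)k(x,y)=\mu(y)k(y,x)$, then the isometry $g\mu\mapsto g$ turns $e^{-tA}$ into a symmetric Markov semigroup on $L^1(\mu)$.

The parameters are
\[
n:=16^{d+3},\qquad \theta:=1/n,\qquad J:=n^n=\theta^{-n},\qquad \tau_j:=n^j\quad(1\le j\le J).
\]

\subsection{The cell}
Let $W:=\{0,1\}^d$. For $0\le l\le d$, let $R_l$ be the Markov operator that keeps the first $l$ letters of a word and replaces the others by independent fair bits. Thus $R_d=I$ and $R_lR_{l'}=R_{\min\{l,l'\}}$. Define
\[
H:=\sum_{l=1}^d4^l(I-R_{l-1}),\qquad a(w):=1+\sum_{l=1}^dw_l4^{-l}\in[1,4/3).
\]
The jump rates of the generator $H$ are symmetric. The number $a(w)$ will be the time at which mass is delivered to the word $w$.

\begin{lemma}\label{lem:cell}
The generator $H$ has the following properties:
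\begin{enumerate}[\rm(a)]
\item $\|z(z+cH)^{-1}\|\le\kappa+\kappa^2$ for all $c>0$ and $z\in\Sigma_\varphi$.
\item If $w,w'$ share their first $l-1$ letters and $1/2\le4^ls\le3/2$, then $e^{-sH}\delta_w(w')\ge\frac15\,2^{l-1-d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) With $R_{-1}:=0$ and $\gamma_l:=c\sum_{1\le i\le l}4^i$, we have $cH=\sum_{l=0}^d\gamma_l(R_l-R_{l-1})$. Let $h(\gamma):=z/(z+\gamma)$. Summation by parts gives
\[
z(z+cH)^{-1}=h(\gamma_d)I+\sum_{l=0}^{d-1}\big(h(\gamma_l)-h(\gamma_{l+1})\big)R_l .
\]
By \eqref{eq:kappa}, $|h|\le\kappa$ and $\int_0^\infty|h'|\le\kappa^2$.

(b) We have $e^{-sH}=\prod_{i=1}^d\big(e^{-4^is}I+(1-e^{-4^is})R_{i-1}\big)$. Keep the first term in the factors with $i<l$, and the second term in the factor $i=l$. The remaining factors are absorbed by $R_{l-1}$. Hence, entrywise,
\[
e^{-sH}\ge e^{-s4^l/3}\big(1-e^{-4^ls}\big)R_{l-1}\ge e^{-1/2}\big(1-e^{-1/2}\big)R_{l-1}\ge\tfrac15R_{l-1}.\qedhere
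\]
\end{proof}

\subsection{The directed chain}
The set $S$ consists of $J$ stages. Stage $j$ has \emph{cell states} $(j,w)$ and \emph{line states} $(j,w,i)$, where $w\in W$ and $1\le i\le n$. For $j\le J$, let $\nu_j$ be the uniform law on the states $(j,w,1)$, $w\in W$. Let $\nu_{J+1}$ be the uniform law on the cell states of stage $J$. The directed chain moves as follows.

$\bullet$ From a cell state of stage $j$ it moves inside that cell, with generator $H/\tau_j$.

$\bullet$ At $(j,w,i)$ it waits an exponential time of rate $q_{j,w}:=n/(\tau_ja(w))\le1$. With probability $\theta$ it then \emph{advances} to $(j,w,i+1)$, or to $(j,w)$ if $i=n$. With probability $1-\theta$ it \emph{leaks} to a state sampled from $\nu_{j+1}$.

We call $A_0$ the generator of this chain.

\begin{lemma}[Accumulation]\label{lem:acc}
If at least $d/2$ letters of $w'$ equal $1$, then for every $j\le J$,
\[
e^{-\tau_ja(w')A_0}\nu_1\big((j,w')\big)\ge\frac{d}{40e}\,\frac1{J2^d}.
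\]
\end{lemma}

\begin{proof}
\step{1}{Punctual arrivals.} A line is completed with probability $\theta^n=1/J$. Hence the chain reaches the lines of stage $j$ with probability $(1-1/J)^{j-1}\ge1/e$. Given this, it chooses a given word $w$ and completes its line with probability $2^{-d}/J$. We condition on all these events.

In a stage $i<j$ the chain has made at most $n$ steps, each of mean duration at most $2\tau_i/n$. The total time spent before stage $j$ thus has mean at most $4\tau_j/n$. It exceeds $4^{-d}\tau_j/12$ with probability at most $48\cdot4^d/n<1/4$.

The time spent in the line of stage $j$ has mean $\tau_ja(w)$ and variance at most $4\tau_j^2/n$. It deviates from its mean by more than $4^{-d}\tau_j/12$ with probability at most $576\cdot16^d/n<1/4$.

Consequently, with unconditional probability at least $2^{-d}/(2eJ)$, the chain enters the cell of stage $j$ at the word $w$, at a time $\tau_j(a(w)+\xi)$ with $|\xi|\le4^{-d}/6$.

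\step{2}{Contribution of one level.} Fix $l$ with $w'_l=1$. There are $2^{d-l}$ words $w$ that share their first $l-1$ letters with $w'$ and have $w_l=0$. For each of them
\[
\tfrac23\,4^{-l}\le a(w')-a(w)\le\tfrac43\,4^{-l},
\]
so that $s:=a(w')-a(w)-\xi$ satisfies $1/2\le4^ls\le3/2$. By the strong Markov property and Lemma \ref{lem:cell}(b), these words contribute at least
\[
2^{d-l}\cdot\frac{2^{-d}}{2eJ}\cdot\frac{2^{l-1-d}}5=\frac1{20e}\,\frac1{J2^d}
\]
to the mass of $(j,w')$ at time $\tau_ja(w')$. Different values of $l$ involve disjoint sets of words, and there are at least $d/2$ such values.
\end{proof}

\subsection{Analyticity of the directed chain}
This is the point where the leaks are needed. The generator $A_0$ is block triangular, and its diagonal blocks are the numbers $q_{j,w}$ and the operators $H/\tau_j$. Its spectrum is therefore contained in $[0,\infty)$.

\begin{lemma}\label{lem:res}
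Let $0<\varphi<\pi$ and assume $n\ge2\kappa$. Then
\[
\|z(z+A_0)^{-1}\|\le K_\varphi:=(\kappa+\kappa^2)e^{32\kappa^2}\qquad\text{for all } z\in\Sigma_\varphi.
\]
\end{lemma}

\begin{proof}
Fix $z$ and put $N(x):=\|z(z+A_0)^{-1}\delta_x\|$. The norm to be estimated is $\max_xN(x)$. By Lemma \ref{lem:cell}(a), $N\le\kappa+\kappa^2=:N_{J+1}$ on cell states. For $j\le J$, let $N_j$ be the larger of $N_{J+1}$ and the maximum of $N$ over the line states of the stages $j,\dots,J$.

Let $x=(j,w,i)$, let $x^+$ be the state to which it advances, and write $q=q_{j,w}$. Then
\[
(z+A_0)\delta_x=(z+q)\delta_x-q\big(\theta\delta_{x^+}+(1-\theta)\nu_{j+1}\big).
\]
Applying $z(z+q)^{-1}(z+A_0)^{-1}$, we obtain
\begin{equation}\label{eq:rec}
N(x)\le|\beta|+|\alpha|\big(\theta N_j+(1-\theta)N_{j+1}\big),\qquad\alpha:=\frac q{z+q},\quad\beta:=\frac z{z+q}.
\end{equation}
Put $u_j:=|z|\tau_j/n$, so that $u_j\le|z|/q\le2u_j$. By \eqref{eq:kappa} and $\alpha+\beta=1$,
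\[
|\alpha|\le\min\{\kappa,\ \kappa/u_j,\ 1+|\beta|\},\qquad|\beta|\le\min\{\kappa,\ 2\kappa u_j\}.
\]

Suppose that $D:=N_j-N_{j+1}>0$, and choose $x$ in stage $j$ with $N(x)=N_j$. If $u_j\ge2\kappa$, then \eqref{eq:rec} gives $N_j\le\kappa+N_j/2$. Thus $N_j\le2\kappa\le N_{j+1}$, a contradiction. So $u_j<2\kappa$. Since $\theta|\alpha|\le1/2$, \eqref{eq:rec} yields
\[
N_{j+1}+D\le|\beta|+(1+|\beta|)N_{j+1}+D/2,
\]
and hence $D\le4|\beta|N_{j+1}\le8\kappa u_jN_{j+1}$. The $u_j$ form a geometric progression of ratio $n\ge2$, and therefore
\[
N_1\le N_{J+1}\prod_{j:\,u_j<2\kappa}(1+8\kappa u_j)\le N_{J+1}e^{32\kappa^2}.\qedhere
\]
\end{proof}

\subsection{Symmetrization}
Give the line state $(j,w,i)$ the rank $\rho=(j-1)n+i$, and give all cell states the rank $nJ+1$. Every jump of the directed chain from a line state increases the rank. Put
\[
\eta:=\frac1{4\tau_J},\qquad\varepsilon:=\frac{\eta}{n^2J2^d},\qquad\mu(x):=\frac{\varepsilon^{\,nJ+1-\rho(x)}}{Z\,J2^d},
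\]
where $Z$ makes $\mu$ a probability. Before dividing by $Z$, the cells have total mass $1$ and the lines have total mass at most $2\varepsilon$. Hence $1\le Z\le3/2$.

For each jump $x\to y$ of rate $k(x,y)$ from a line state $x$, we introduce the reverse jump $y\to x$, with rate $k(x,y)\mu(x)/\mu(y)\le\varepsilon k(x,y)$. Let $V$ be the generator of these reverse jumps. There are $nJ2^d$ line states, each with total rate at most $1$. So the total reverse rate from any state is at most $\eta/n$, and $\|V\|\le2\eta/n$. Finally, with $\Pi\nu:=\nu(S)\mu$, we define
\[
A:=A_0+V+\eta(I-\Pi),\qquad f:=\frac{\mathrm{d}\nu_1}{\mathrm{d}\mu}.
\]
Both $A_0+V$ and $I-\Pi$ are reversible with respect to $\mu$. Hence $e^{-tA}$ is a symmetric Markov semigroup.

\begin{proof}[Proof of Theorem \ref{thm:chain}]
(b) The operator $A_0+V$ is nonnegative on $L^2(\mu)$ and commutes with $\Pi$. Thus $\|e^{-zA}-\Pi\|_{2\to2}\le e^{-\eta\Real z}$, and all norms on a finite set are equivalent.

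\smallskip
(a) Fix $\omega$, and choose $\varphi$ as in \eqref{eq:criterion}. By (b), finitely many values of $d$ can be ignored, so we assume $n\ge4\kappa K_\varphi$. The measures of total mass zero form a subspace that is invariant under $A_0$ and $V$. On this subspace $z+A=(z+\eta+A_0)+V$. For $z\in\Sigma_\varphi$ we also have $z+\eta\in\Sigma_\varphi$, so Lemma \ref{lem:res} and \eqref{eq:kappa} give
\[
\|(z+\eta+A_0)^{-1}\|\le\frac{\kappa K_\varphi}{|z|+\eta},\qquad\|V(z+\eta+A_0)^{-1}\|\le\frac{2\kappa K_\varphi}n\le\frac12 .
\]
By the Neumann series, $\|z(z+A)^{-1}\|\le2\kappa K_\varphi$ on the subspace. Moreover $A\mu=0$. Writing $\nu=\Pi\nu+(\nu-\Pi\nu)$, we obtain $\|z(z+A)^{-1}\|\le1+4\kappa K_\varphi$ on all measures. Now apply \eqref{eq:criterion}.

\smallskip
(c) We have $\|f\|_\infty=ZJ\varepsilon^{-nJ}$ and $\log(1/\varepsilon)\le2J\log n$. Hence $\log\|f\|_\infty\le J^3=n^{3n}$, and
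\[
\log\log\log\|f\|_\infty\le2\log n\le23d .
\]

\smallskip
(d) The chain generated by $A$ has all the jumps of the directed chain, plus additional jumps of total rate at most $2\eta$. Therefore $e^{-tA}\ge e^{-2\eta t}e^{-tA_0}\ge e^{-1}e^{-tA_0}$ entrywise for $t\le2\tau_J$. Let $G$ be the set of cell states $x=(j,w')$ such that at least $d/2$ letters of $w'$ equal $1$, and let $t(x):=\tau_ja(w')$. Then $\mu(G)\ge1/(2Z)\ge1/3$. Since $\mu(x)\le1/(J2^d)$, Lemma \ref{lem:acc} gives $e^{-t(x)A}f(x)\ge d/(40e^2)\ge d/300$.
\end{proof}

\section{Divergence almost everywhere}\label{sec:div}

We can now answer the question of the Introduction. The case $f\in L^1$ corresponds to $\psi\equiv1$ below, and $\ell$ is defined in \eqref{eq:Phi}.

\begin{theorem}[Divergence for a Ritt operator]\label{thm:div}
Let $\psi:[0,\infty)\to[1,\infty)$ be nondecreasing, with $\liminf_{s\to\infty}\psi(s)/\ell(s)=0$. There are a probability space $(\Omega,\mu)$, a symmetric Markov semigroup $(P_t)$ with bounded generator, and a function $f\ge0$ such that:
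\begin{enumerate}[\rm(a)]
\item \textup{(Analyticity)} $P_z$ is uniformly bounded on $L^1$ in $\Sigma_\omega$, for every $\omega<\pi/2$. In particular \eqref{A} holds, and $T:=P_1$ is a positive definite symmetric Markov operator that is Ritt on $L^1$ and on $L^\infty$.
\item \textup{(Integrability)} $\int f\psi(f)\dd\mu<\infty$.
\item \textup{(Divergence)} $\limsup_{k\to\infty}T^kf=+\infty$ almost everywhere.
\end{enumerate}
\end{theorem}

\begin{proof}
\step{1}{Choice of the factors.} For $m\ge1$, take $\sigma_m$ large with $\psi(\sigma_m)/\ell(\sigma_m)$ small. Let $d_m$ be the largest integer with $\exp\exp\exp(23d_m)\le\sigma_m$. As $d_m$ is comparable to $\ell(\sigma_m)$, we can arrange that
\begin{equation}\label{eq:dm}
1\le\psi(\sigma_m)\le\frac{d_m}{m2^m}.
\end{equation}
Let $S_m,\mu_m,A_m,f_m,G_m,\eta_m$ be given by Theorem \ref{thm:chain} with $d=d_m$.

We slow these chains down at very different rates. Start with $r_1:=1$. Given $r_m$, choose a multiple $s_m\ge m$ of $4^{d_m}$ so large that $B_m:=A_m/s_m$ satisfies the first inequality in
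\begin{equation}\label{eq:sep}
r_m\|B_m\|_{1\to1}\le2^{-m},\qquad C_{d_m}\exp\Big(-\frac{\eta_mr_{m+1}}{m\,s_m}\Big)\le2^{-m}.
\end{equation}
Then choose $r_{m+1}\ge2r_m$ so large that the second one holds.

Let $(\Omega,\mu):=\prod_m(S_m,\mu_m)$, and let $B_m$ act on the $m$-th variable. The series $A:=\sum_mB_m$ converges in operator norm on $L^1$, and by symmetry and interpolation on every $L^p$. The semigroup $P_z:=e^{-zA}=\prod_me^{-zB_m}$ is symmetric Markov for real $z\ge0$.

\step{2}{Analyticity.} Fix $\omega<\pi/2$ and an integer $m_0\ge1/\cos\omega$. Let $z\in\Sigma_\omega$. Choose $m\ge0$ with $r_m\le|z|<r_{m+1}$, where $r_0:=0$. By \eqref{eq:sep} and Theorem \ref{thm:chain}(b),
\[
\|e^{-zB_k}\|_{1\to1}\le e^{2^{-k}}\quad\text{if } k>m,\qquad\|e^{-zB_k}\|_{1\to1}\le1+2^{-k}\quad\text{if } m_0\le k<m .
\]
In the second case we used $\Real z\ge r_{k+1}/k$. At most $m_0$ factors remain, and each of them is bounded by $C_\omega\ge1$. Hence $\|P_z\|_{1\to1}\le e\,C_\omega^{m_0}$.

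This gives \eqref{A}. Condition \eqref{R} follows from $T^k(I-T)=\int_k^{k+1}AP_t\dd t$, and it passes to $L^\infty$ by duality.

\step{3}{The datum.} Regard $g_m:=mf_m/d_m$ as a function of the $m$-th variable. Then $g_m\le\sigma_m$, and \eqref{eq:dm} gives
\[
\int g_m\dd\mu\le\int g_m\psi(g_m)\dd\mu\le2^{-m}.
\]
In particular $g_m\to0$ a.e., so the supremum $f:=\sup_mg_m$ is attained a.e. Thus $f\psi(f)\le\sum_mg_m\psi(g_m)$, which proves (b).

If $x_m\in G_m$, then $k:=s_mt(x_m)$ is an integer, $k\ge m$, and
\[
T^kf(x)\ge T^kg_m(x)=\frac m{d_m}\,e^{-t(x_m)A_m}f_m(x_m)\ge\frac m{300}.
\]
The events $\{x_m\in G_m\}$ are independent and have probability at least $1/3$. Almost every $x$ therefore belongs to infinitely many of them, and (c) follows.
\end{proof}

\begin{corollary}[Square function and variation]
For $T$ and $f$ as in Theorem \ref{thm:div},
\[
\sum_{k\ge1}k\,|T^kf-T^{k-1}f|^2=+\infty\qquad\text{almost everywhere},
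\]
and the $q$-variation of $(T^kf)_{k\ge0}$ is infinite a.e.\ for every $q<\infty$. Hence none of these operators is of weak type $(1,1)$.
\end{corollary}

\begin{proof}
An unbounded sequence has infinite $q$-variation. For the square function, write
\[
T^Nf-\frac1{N+1}\sum_{k=0}^NT^kf=\frac1{N+1}\sum_{k=1}^Nk\,(T^kf-T^{k-1}f).
\]
By the Cauchy--Schwarz inequality, the right-hand side is bounded by the square root of the series. The ergodic averages on the left are bounded a.e., by Hopf's maximal theorem.
\end{proof}

\section{The endpoint maximal inequality}\label{sec:max}

\begin{theorem}[Maximal inequality in $L\log\log\log L$]\label{thm:max}
Let $(P_t)$ be a symmetric Markov semigroup satisfying \eqref{A}. Then:
\begin{enumerate}[\rm(a)]
\item \textup{(Weak type bound)} There is $C$, depending only on $C_0$, such that for all $f\in L^1$ and $\lambda>0$,
\[
\mu\{Mf>\lambda\}\le C\int_\Omega\Phi\big(|f|/\lambda\big)\dd\mu .
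\]
\item \textup{(Convergence)} If $\int\Phi(|f|)\dd\mu<\infty$, then $P_tf$ converges a.e.\ as $t\to0^+$ and as $t\to\infty$.
\item \textup{(Discrete time)} If $T$ is a symmetric Markov operator satisfying \eqref{R}, then \textup{(a)} holds for $\sup_k|T^kf|$, and $T^kf$ converges a.e.\ whenever $\int\Phi(|f|)\dd\mu<\infty$.
\end{enumerate}
\end{theorem}

In combination with Theorem \ref{thm:div}, this gives a complete description.

\begin{corollary}[The exact class]\label{cor:iff}
Let $\psi:[0,\infty)\to[1,\infty)$ be nondecreasing. The following are equivalent:
\begin{enumerate}[\rm(a)]
\item For every symmetric Markov operator $T$ that is Ritt on $L^1$, the sequence $T^kf$ converges a.e.\ whenever $\int|f|\psi(|f|)\dd\mu<\infty$.
\item For every symmetric Markov semigroup satisfying \eqref{A}, $P_tf$ converges a.e.\ as $t\to\infty$ whenever $\int|f|\psi(|f|)\dd\mu<\infty$.
\item $\displaystyle\liminf_{s\to\infty}\frac{\psi(s)}{\log\log\log s}>0$.
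\end{enumerate}
\end{corollary}

To prove Theorem \ref{thm:max} we replace $M$ by its restriction to a grid with $K$ times in each dyadic block,
\[
\Gamma_K:=\big\{2^k(1+i/K):k\in\Z,\ 0\le i<K\big\},\qquad M_Kf:=\sup_{t\in\Gamma_K}|P_tf| .
\]
For data of height $\Lambda$, analyticity allows us to take $K$ of order $(\log\log\Lambda)^2$. The grid then costs a factor $\log K$. This accounts for the three logarithms.

\subsection{Time derivatives}
Under \eqref{A}, the factorial growth of the derivatives has a rate that does not deteriorate as $p\to1$. Step 1 below is the interpolation argument of Weis \cite{Wei01}, with the constants tracked.

\begin{lemma}\label{lem:der}
Assume \eqref{A}. There is $C_1=C_1(C_0)$ such that for $1<p\le2$, $1\le s\le2$ and all integers $q\ge2$,
\[
\Big\|\sup_{k\in\Z}\big|(2^kA)^qP_{2^ks}f\big|\Big\|_p\le C_1^q\,q!\,(p')^2\|f\|_p .
\]
\end{lemma}

\begin{proof}
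It is enough to let $k$ range over a finite set. Put $\theta_1:=\theta_0/2$, with $\theta_0$ as in Remark \ref{rem:sector}.

\step{1}{A vector-valued bound.} We claim that
\begin{equation}\label{eq:vec}
\|(P_{2^kz}g_k)_k\|_{L^p(\ell^2)}\le2p'\,\|(g_k)_k\|_{L^p(\ell^2)}\qquad\text{for } z\in\Sigma_{\theta_1}.
\end{equation}
Let $b:=(2/p)\arg z$, so that $|b|\le\theta_0$. In the strip $0\le\Real\zeta\le1$ consider the bounded analytic family
\[
U_\zeta(g_k)_k:=\big(P_{2^k|z|e^{ib\zeta}}\,g_k\big)_k .
\]
If $\Real\zeta=0$, all the times are real. By positivity and Theorem \ref{thm:classical}(a), $U_\zeta$ then has norm at most $p'$ on $L^p(\ell^\infty)$. If $\Real\zeta=1$, it has norm at most $2$ on $L^p(\ell^p)$, by \eqref{eq:sector}. Stein's interpolation theorem at $\zeta=p/2$ gives \eqref{eq:vec}.

\step{2}{Telescoping.} Let $F(z):=(P_{2^kz}f)_k$ and
\[
F_0(z):=F(z+\tfrac12)-F(z+1)=\big(P_{2^kz}(P_{2^{k-1}}f-P_{2^k}f)\big)_k .
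\]
By \eqref{eq:vec} and Theorem \ref{thm:classical}(c), $\|F_0(z)\|_{L^p(\ell^2)}\le2(p')^2\|f\|_p$ in $\Sigma_{\theta_1}$. Cauchy's estimate gives, for $\sigma>0$,
\[
\|F_0^{(q)}(\sigma)\|_{L^p(\ell^2)}\le2(p')^2\,q!\,(\sigma\sin\theta_1)^{-q}\|f\|_p .
\]
By \eqref{eq:sector}, $F^{(q)}(\sigma)\to0$ as $\sigma\to\infty$. Hence $F^{(q)}(s)=\sum_{j\ge0}F_0^{(q)}\big(s+(j-1)/2\big)$. Since $s+(j-1)/2\ge(j+1)/2$ and $q\ge2$, the series converges and the lemma follows with $C_1=4/\sin\theta_1$.
\end{proof}

\subsection{Reduction to a grid}
We fix an integer $Q\ge2C_1$.

\begin{lemma}\label{lem:sample}
Assume \eqref{A}. Let $1<p\le2$, $f\in L^p$, let $r\ge1$ be an integer, and put $K:=2r^2Q$. There is a function $\mathcal E\ge0$ such that
\[
Mf\le2M_Kf+3\mathcal E\qquad\text{and}\qquad\|\mathcal E\|_p\le Q\,2^{-r}(p')^2\|f\|_p .
\]
\end{lemma}

\begin{proof}
With $s$ running over $\{1+i/Q:0\le i<Q\}$, define
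\[
\mathcal E:=\sum_s\sum_{q>r}\frac{Q^{-q}}{q!}\sup_{k\in\Z}\big|(2^kA)^qP_{2^ks}f\big| .
\]
The bound on its norm follows from Lemma \ref{lem:der}. The intervals $I=2^k[s,s+1/Q]$ cover $(0,\infty)$. For a.e.\ $x$, on each of them the function $t\mapsto P_tf(x)$ differs by at most $\mathcal E(x)$ from its Taylor polynomial $h$ of degree $r$ at the left endpoint.

Markov's inequality for polynomials states that $\max_I|h'|\le2r^2|I|^{-1}\max_I|h|$. Every point of $I$ is within distance $|I|/(4r^2)$ of $I\cap\Gamma_K$. Therefore
\[
\max_I|h|\le2\max_{I\cap\Gamma_K}|h|\le2M_Kf(x)+2\mathcal E(x).\qedhere
\]
\end{proof}

\subsection{The maximal function on a grid}
Analyticity on $L^1$ plays no role in the next result. Its first step is the domination principle of potential theory.

\begin{lemma}\label{lem:grid}
Let $K\ge2$ and $B\ge16\log K$. Let $E\subset\Omega$, and let $t:E\to\Gamma_K$ be measurable with finitely many values. There is $F\subset E$ such that
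\[
\mu(E\setminus F)\le\frac{30}B\,\mu(E)\qquad\text{and}\qquad\int_FP_{t(x)}f(x)\dd\mu(x)\le B\|f\|_1\quad\text{for all } f\ge0 .
\]
\end{lemma}

\begin{proof}
Let $t_1<\dots<t_N$ be the values of $t(\cdot)$, and let $E_i$ be the corresponding level sets. Define
\[
v_i:=\sum_{j\ge i}P_{t_j-t_i}\one_{E_j},\qquad F_i:=E_i\cap\{v_i\le B\},\qquad F:=\bigcup_iF_i .
\]

\step{1}{The integral bound.} Let $h_i:=\sum_{j\ge i}P_{t_j-t_i}\one_{F_j}$. On $F_i$ we have $h_i\le v_i\le B$. Outside $F_i$ we have $h_i=P_{t_{i+1}-t_i}h_{i+1}$ if $i<N$, and $h_N=0$. Backward induction gives $h_i\le B$ a.e.\ for all $i$. By symmetry,
\[
\int_FP_{t(x)}f(x)\dd\mu(x)=\sum_i\langle\one_{F_i},P_{t_i}f\rangle=\langle P_{t_1}h_1,f\rangle\le B\|f\|_1 .
\]

\step{2}{Nearby times.} Let $E^k:=\{x\in E:2^k\le t(x)<2^{k+1}\}$. If $2^k\le t_i<2^{k+1}$, split $v_i=v_i^{\rm near}+v_i^{\rm far}$ according to whether $t_j<2^{k+2}$ or not. We use Theorem \ref{thm:classical}(b) with $q:=B/(2e)\ge2$, which gives
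\[
\mu\{v_i^{\rm near}>B/2\}\le(2q/B)^q\mu(E^k\cup E^{k+1})=e^{-B/(2e)}\mu(E^k\cup E^{k+1}).
\]
There are at most $K\le e^{B/(4e)}$ indices $i$ for each $k$. Hence
\[
\sum_i\mu\{v_i^{\rm near}>B/2\}\le2e^{-B/(4e)}\mu(E)\le\frac{8e}B\,\mu(E).
\]

\step{3}{Distant times.} We claim that $\sum_i\langle\one_{E_i},v_i^{\rm far}\rangle\le4\mu(E)$. Insert the identity
\[
P_{t_j-t_i}=P_{t_j}+\int_0^{t_i}AP_{t_j-s}\dd s .
\]
By positivity and Theorem \ref{thm:classical}(b), the first term contributes at most $\langle\one_E,\sum_jP_{t_j}\one_{E_j}\rangle\le2\mu(E)$. For the second term, put
\[
g_m:=\sum_{j:\,2^m\le t_j<2^{m+1}}P_{t_j-2^m}\one_{E_j},\qquad\text{so that}\qquad\|g_m\|_2\le2\mu(E^m)^{1/2}.
\]
By the spectral theorem, $\|AP_\sigma\|_{2\to2}\le1/(e\sigma)$. The pair of blocks $(k,m)$, with $m\ge k+2$, therefore contributes
\[
\int_0^{2^{k+1}}\big\langle\one_{E^k\cap\{t>s\}},AP_{2^m-s}\,g_m\big\rangle\dd s\le\frac8e\,2^{k-m}\mu(E^k)^{1/2}\mu(E^m)^{1/2}.
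\]
By the Cauchy--Schwarz inequality, the sum over these pairs is at most $(4/e)\mu(E)$. This proves the claim, and it follows that
\[
\sum_i\mu\big(E_i\cap\{v_i^{\rm far}>B/2\}\big)\le\frac8B\,\mu(E).
\]
We add this to the bound of Step 2 and note that $8e+8<30$.
\end{proof}

\subsection{Proof of the maximal inequality}

\begin{proof}[Proof of Theorem \ref{thm:max}]
For (a) we may assume $f\ge0$ and $\lambda=1$. All constants depend only on $C_0$.

\step{1}{Layers.} For $j\ge0$ let $\Lambda_j:=\exp\exp\exp(2^j)$. Put $f_0:=f\one_{\{f\le\Lambda_0\}}$ and $f_j:=f\one_{\{\Lambda_{j-1}<f\le\Lambda_j\}}$ for $j\ge1$. Then
\begin{equation}\label{eq:layers}
\sum_{j\ge0}2^j\|f_j\|_1\le2\int\Phi(f)\dd\mu .
\end{equation}
With $p_j:=1+1/\log\Lambda_j$, we have $\|f_j\|_{p_j}^{p_j}\le e\|f_j\|_1$ and $p_j'=1+\exp\exp(2^j)$.

\step{2}{Sampling each layer.} Let $r_j$ be the least positive integer with $Q\,2^{-r_j}(p_j')^2\le2^{-j-4}$, and let $K_j:=2r_j^2Q$. Then $r_j\le C\exp(2^j)$, and so $\log K_j\le C2^j$. Lemma \ref{lem:sample} gives
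\[
Mf_j\le2M_{K_j}f_j+3\mathcal E_j,\qquad\mu\{\mathcal E_j>2^{-j-4}\}\le\|f_j\|_{p_j}^{p_j}\le e\|f_j\|_1 .
\]
Since $Mf\le\sum_jMf_j$, outside a set of measure at most $e\|f\|_1$ we have
\[
Mf\le2\sum_jM_{K_j}f_j+\frac38 .
\]
It remains to estimate the measure of the set where $\sum_jM_{K_j}f_j>1/4$.

\step{3}{Summing the layers.} By monotone convergence, it suffices to bound, uniformly in $N$, the measure of
\[
E:=\Big\{\sum_{j\le N}\ \max_{t\in\Gamma_{K_j}\cap[2^{-N},2^N]}P_tf_j>\frac14\Big\}.
\]
Let $t_j(x)$ be the first time at which the $j$-th maximum is attained. Apply Lemma \ref{lem:grid} to $E$ and $t_j(\cdot)$, with
\[
B_j:=\max\{16\log K_j,\ 120\cdot2^j\}\le C2^j .
\]
We get sets $F_j\subset E$ with $\mu(E\setminus F_j)\le2^{-j-2}\mu(E)$. Their intersection $F$ has measure at least $\mu(E)/2$. Hence
\[
\frac{\mu(E)}8\le\sum_{j\le N}\int_FP_{t_j(x)}f_j(x)\dd\mu(x)\le\sum_{j\le N}B_j\|f_j\|_1 .
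\]
Part (a) now follows from \eqref{eq:layers}.

\step{4}{Convergence and discrete time.} Let $\int\Phi(|f|)\dd\mu<\infty$ and $g_N:=f\one_{\{|f|>N\}}$. By Theorem \ref{thm:classical}(d), the limiting oscillation of $P_tf$, at $0$ or at $\infty$, is at most $2Mg_N$ a.e. For each $\lambda>0$, $\int\Phi(|g_N|/\lambda)\dd\mu\to0$ by dominated convergence. Thus (a) implies (b). Part (c) follows from (a), (b) and Lemma \ref{lem:disc}.
\end{proof}

\section{Comments and open problems}\label{sec:open}

$\bullet$ The three logarithms are visible in the construction. To count the same mass $d$ times we need lines of length $n\approx16^d$. The leaks force us to use $J=n^n$ stages. Reversibility then forces the density to drop at every stage, so the height of $f$ is exponential in a power of $J$.

$\bullet$ Theorem \ref{thm:div} refutes the endpoint statement for positive Ritt contractions in general, since symmetric Markov operators are a special case. On the other hand, our proof of Theorem \ref{thm:max} uses symmetry, through Rota's theorem and the spectral theorem. We have not treated nonsymmetric operators there.

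$\bullet$ Our generators are of pure jump type. We do not know whether the example can be realized by a Laplace--Beltrami operator whose heat semigroup is bounded analytic on $L^1$.

$\bullet$ The chain leaks on the lines but not in the cells, so it is far from translation invariant. For this reason it says nothing about the convolution powers studied in \cite{BeCa99,Cun16}, or about the dependence on the dimension in \cite{SpSt26,WYZZZ26}.

\appendix
\section{From semigroups to powers}

\begin{lemma}\label{lem:disc}
Let $T$ be a symmetric Markov operator satisfying \eqref{R}, and put $A:=I-T$. Then $P_t:=e^{-tA}$ is a symmetric Markov semigroup satisfying \eqref{A}. Moreover, for every $f\in L^1$,
\[
\Big\|\sup_{k\ge0}|T^kf-P_kf|\Big\|_1\le C(C_0)\|f\|_1,\qquad\text{and}\qquad T^kf-P_kf\to0\quad\text{a.e.}
\]
\end{lemma}

\begin{proof}
All operator norms are taken on $L^1$. Since $P_t=e^{-t}\sum_kt^kT^k/k!$, the semigroup is symmetric Markov, and
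\[
\|AP_t\|\le e^{-t}\sum_{k\ge0}\frac{C_0\,t^k}{(k+1)!}\le\frac{C_0}t .
\]
We split $T^k$ and $P_k$ into two or three factors and use $\|A\|\le2$. This gives
\[
\|A^qT^k\|+\|A^qP_k\|\le C(k+1)^{-q}\qquad\text{for } q=2,3.
\]
Expanding the exponential, $T-P_1=A^2Y$, where $Y$ is a power series in $A$ with $\|Y\|\le e^2$. Hence, for $k\ge1$,
\[
D_k:=T^k-P_k=\sum_{i=0}^{k-1}T^iA^2YP_{k-1-i}.
\]
In each term, one of $i$ and $k-1-i$ is at least $(k-1)/2$. So $\|D_k\|\le C/k$ and $\|AD_k\|\le C/k^2$. Finally,
\[
D_{k+1}-D_k=-AD_k+A^2YP_k,
\]
and therefore $\sum_{k\ge0}\|D_{k+1}-D_k\|\le C$. As $D_0=0$, this proves the maximal bound and shows that $D_kf$ converges a.e. The limit is zero because $\|D_k\|\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BeCa99} A.~Bellow and A.~P.~Calder\'on. A weak-type inequality for convolution products. In \emph{Harmonic Analysis and Partial Differential Equations}, pages 41--48. Univ. Chicago Press, 1999.

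\bibitem{Bur88} D.~L.~Burkholder. Sharp inequalities for martingales and stochastic integrals. \emph{Ast\'erisque}, 157--158:75--94, 1988.

\bibitem{CoCuLi14} G.~Cohen, C.~Cuny, and M.~Lin. Almost everywhere convergence of powers of some positive $L_p$ contractions. \emph{J. Math. Anal. Appl.}, 420:1129--1153, 2014.

\bibitem{Cun16} C.~Cuny. On the Ritt property and weak type maximal inequalities for convolution powers on $\ell^1(\Z)$. \emph{Studia Math.}, 235:47--85, 2016.

\bibitem{HuRe23} J.~Hults and K.~Reinhold-Larsson. Square functions for Ritt operators in $L^1$. Preprint.

\bibitem{LMXu12a} C.~Le Merdy and Q.~Xu. Maximal theorems and square functions for analytic operators on $L^p$-spaces. \emph{J. Lond. Math. Soc. (2)}, 86:343--365, 2012.

\bibitem{LMXu12b} C.~Le Merdy and Q.~Xu. Strong $q$-variation inequalities for analytic semigroups. \emph{Ann. Inst. Fourier}, 62:2069--2097, 2012.

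\bibitem{Lyu99} Yu.~Lyubich. Spectral localization, power boundedness and invariant subspaces under Ritt's type condition. \emph{Studia Math.}, 134:153--167, 1999.

\bibitem{NaZe99} B.~Nagy and J.~Zem\'anek. A resolvent condition implying power boundedness. \emph{Studia Math.}, 134:143--151, 1999.

\bibitem{Orn68} D.~Ornstein. On the pointwise behavior of iterates of a self-adjoint operator. \emph{J. Math. Mech.}, 18:473--477, 1968.

\bibitem{Paz83} A.~Pazy. \emph{Semigroups of Linear Operators and Applications to Partial Differential Equations}. Springer, 1983.

\bibitem{Rot62} G.-C.~Rota. An ``Alternierende Verfahren'' for general positive operators. \emph{Bull. Amer. Math. Soc.}, 68:95--102, 1962.

\bibitem{SpSt26} D.~Spector and C.~B.~Stockdale. The weak-type $(1,1)$ bound for the Hardy--Littlewood maximal function is $O(\sqrt n\log n)$. arXiv:2609.05377, 2026.

\bibitem{Ste61} E.~M.~Stein. On the maximal ergodic theorem. \emph{Proc. Nat. Acad. Sci. U.S.A.}, 47:1894--1897, 1961.

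\bibitem{Ste70} E.~M.~Stein. \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}. Princeton Univ. Press, 1970.

\bibitem{Tao15} T.~Tao. Failure of the $L^1$ pointwise and maximal ergodic theorems for the free group. \emph{Forum Math. Sigma}, 3:e27, 2015.

\bibitem{TaWa85} S.~J.~Taylor and N.~A.~Watson. A Hausdorff measure classification of polar sets for the heat equation. \emph{Math. Proc. Cambridge Philos. Soc.}, 97:325--344, 1985.

\bibitem{WYZZZ26} Z.~Wang, J.~Yu, F.~Zhang, X.~Zhang, and S.~Zhao. The Lebesgue differentiation theorem in infinite dimensions. arXiv:2612.15441, 2026.

\bibitem{Wei01} L.~Weis. A new approach to maximal $L_p$-regularity. In \emph{Evolution Equations and Their Applications in Physical and Life Sciences}, pages 195--214. Dekker, 2001.

\end{thebibliography}

\end{document}
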